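\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}\newcommand{\Ad}{\mathbb A}\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}\newcommand{\cR}{\mathcal R}\newcommand{\cA}{\mathcal A}
\newcommand{\fM}{\mathfrak M}\newcommand{\fv}{\mathfrak v}\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\nrd}{nrd}\DeclareMathOperator{\Off}{Off}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

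\begin{document}

\title[Inverse localization on arithmetic surfaces]{Inverse localization for the Laplacian\\ on arithmetic hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which solutions of the Helmholtz equation $\Delta v+v=0$ on $\RR^2$ are limits of high energy eigenfunctions of a fixed closed hyperbolic surface, rescaled to the wavelength around a fixed point. Berry's random wave conjecture predicts that all of them are, but the known constructions rely on the very degenerate eigenvalues of integrable systems. We prove this inverse localization property, unconditionally, for every closed hyperbolic surface derived from a quaternion algebra over $\QQ$, at every point of a dense $G_\delta$ set. The approximating functions are individual Hecke eigenfunctions, so no degeneracy is used. As an application, their nodal sets realize every nesting of ovals in every open set.
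\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian surface and let $\psi$ be a real eigenfunction, $\Delta_M\psi+\lambda\psi=0$. To observe $\psi$ at the scale of its wavelength, take a frame at a point $p$, that is, a linear isometry $e:\RR^2\to T_pM$, and set
\[
\psi^e(x):=\psi\big(\exp_p(\lambda^{-1/2}e\,x)\big).
\]
Any limit of such functions as $\lambda\to\infty$ solves the Helmholtz equation
\begin{equation}\label{Helm}
\Delta v+v=0 .
\end{equation}
The Laplacian has the \emph{inverse localization property} at $p$ if, conversely, every real solution of \eqref{Helm} on $\RR^2$ is such a limit. The normalization of the eigenfunctions is free.

Results of this kind are known for round spheres~\cite{EPT}, for some flat tori~\cite{EGP2}, for the harmonic oscillator~\cite{EHP} and for some integrable polygons~\cite{EGP3}. In negative curvature, Enciso, Garc\'ia-Ruiz and Peralta-Salas~\cite{EGP1} approximated even and odd solutions by bound states of the hyperbolic harmonic oscillator, with a curvature that tends to zero as the approximation improves. In all these cases the desired shape is built by superposing many eigenfunctions with the same eigenvalue.

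On a closed hyperbolic surface no such degeneracy is expected, but there is another reason to believe in inverse localization. Berry's conjecture~\cite{Be} says that the eigenfunctions of a chaotic system look locally like a Gaussian random solution of \eqref{Helm}, and this random solution comes close to any given one with positive probability (see~\cite{GR} for the precise implication). Whether a compact hyperbolic surface has the inverse localization property is raised in~\cite[Section 1]{EGP3}, where it is described as beyond current reach.

Our objective is to answer this question for a classical family of surfaces. Let $D$ be a quaternion division algebra over $\QQ$ with $D\otimes\RR\simeq M_2(\RR)$, let $\cO$ be a maximal order, and let $\Gamma\subset \mathrm{PSL}_2(\RR)$ be its group of units of norm one, modulo $\pm1$. The quotient $M_0:=\Gamma\backslash\HH^2$ is a compact orbifold. A closed hyperbolic surface is \emph{derived from $D$} if it is the quotient of $\HH^2$ by a torsion-free subgroup of finite index in $\Gamma$. For instance, when $D$ has discriminant $26$, $M_0$ is itself a surface of genus two. A \emph{Hecke eigenfunction} is a real joint eigenfunction of the Laplacian and the Hecke operators of $M_0$, or its pullback to a covering.

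\begin{theorem}\label{T1}
Let $M$ be a closed hyperbolic surface derived from a quaternion algebra over $\QQ$. There is a dense $G_\delta$ set of points $p\in M$ with the following property. Given a frame $e$ at $p$, a real solution $v$ of \eqref{Helm} on $\RR^2$, a ball $B\subset\RR^2$, an integer $k$ and $\varepsilon>0$, there are Hecke eigenfunctions $\psi$, with arbitrarily large eigenvalue, such that
\[
\|\psi^e-v\|_{C^k(B)}<\varepsilon .
\]
\end{theorem}

Compared with~\cite{EGP1}, there is no potential, no parity assumption, and the metric is fixed. A Hecke eigenfunction is determined up to a constant by its Hecke eigenvalues, so there is also nothing to superpose.

The nodal domains inside a contractible nodal oval form a rooted tree under adjacency. Every finite rooted tree arises in this way, stably under $C^1$ perturbations, from some solution of \eqref{Helm} \cite{SW,CS}. Theorem~\ref{T1} therefore gives:

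\begin{corollary}
Let $M$ be as above. Given a nonempty open set and a finite rooted tree, infinitely many Hecke eigenfunctions have a nodal oval of diameter $O(\lambda^{-1/2})$ in that set whose interior realizes the tree.
\end{corollary}

Earlier work on nodal domains of Hecke eigenfunctions, such as~\cite{GRS,JJ}, counts the domains that meet the fixed curve of a reflection (see~\cite{Ze} for recent work on the counting problem). That method does not prescribe the shape of the nodal set.

\begin{remark}
Some points must be excluded in Theorem~\ref{T1}. The Atkin--Lehner involutions of $M_0$ include a half-turn, and around its fixed points every Hecke eigenfunction is even or odd.
\end{remark}

\begin{remark}
We find the shapes at places where $\psi$ is unusually large. Thus we establish a consequence of Berry's conjecture, but not the conjecture, and we do not claim that the set of points in Theorem~\ref{T1} has positive measure.
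\end{remark}

Let us describe the proof. Around a CM point, suitable averages of the Fourier--Bessel coefficients of $\psi$ are toric periods, whose squares are central $L$-values by Waldspurger's formula. We first weight the eigenfunctions so as to pin their Hecke eigenvalues at small primes. This makes a chosen finite set of periods much larger, on average, than all the others. It is a variant of the amplification of Iwaniec--Sarnak~\cite{IS} and Mili\'cevi\'c~\cite{Mi}. We then show that a fixed proportion of these periods are large for one and the same $\psi$. For this we use mollified moments, as was done for other Rankin--Selberg families in~\cite{KMV,WW}, with the Fourier representation of sieve weights from~\cite[Appendix D]{GT}.

At this stage the large periods are known only up to powers of $\log\lambda$, which is far from enough to prescribe a shape. The main new idea is to keep $\psi$ and move the point. By a relation familiar from the theory of Heegner points, passing to a Hecke neighbor multiplies each period by an explicit factor. We set aside a stock of primes for which these factors are known, and choose among them \emph{after} $\psi$ has been selected. This gives the periods any ratios we like. Finally, Euclidean translations make the phases independent, in the spirit of Bourgain's derandomization~\cite{Bo}.

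Section~\ref{S2} contains the arithmetic setting. In Section~\ref{S3} we deduce Theorem~\ref{T1} from a statement about finitely many Bessel modes. That statement is proved in Section~\ref{S5}, using the moment estimates of Section~\ref{S4}. Two standard estimates are collected in the Appendix.

\section{Hecke eigenfunctions around CM points}\label{S2}

For the basic facts on quaternion algebras and their automorphic forms we refer to~\cite{Vo,JL}. Let $N$ be the discriminant of $D$, let $G:=D^\times/\QQ^\times$, and let $U$ be the image of $\widehat\cO^\times$ in the finite adelic group $G(\Ad_f)$. By strong approximation,
\[
G(\QQ)\backslash G(\Ad)/U=\Gamma\backslash\mathrm{PSL}_2(\RR)=:SM_0
\]
is the bundle of oriented frames of $M_0$. For $l$ prime to $N$, let $f_l$ be $l^{-1/2}$ times the indicator function of the image in $G(\Ad_f)$ of $\{g\in\widehat\cO:\nrd g\in l\widehat\ZZ^\times\}$. The $l$-th Hecke operator is right convolution with $f_l$, where $U$ has volume one.

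In spectral sums, $\psi$ runs over an orthonormal basis of $L^2(M_0)$ consisting of Hecke eigenfunctions. We write $\lambda=\frac14+t_\psi^2$ for the Laplace eigenvalue and $b_\psi(l)$ for the Hecke eigenvalues. Each nonconstant $\psi$ generates an irreducible representation $\pi_\psi$. It corresponds by Jacquet--Langlands to a Maass newform of level $N$ with the same eigenvalues, and different $\psi$ give different newforms. We set $\omega_\psi:=1/L(1,\mathrm{Ad}\,\pi_\psi)>0$. The Hecke eigenvalues of every infinite-dimensional automorphic representation with a $U$-fixed vector satisfy $|b(p)|\le2p^{1/4}$~\cite{GJ}.

Fix an imaginary quadratic field $K$, of discriminant $-d_K<-4$, in which all primes dividing $N$ are inert. Let $\eta$ be its quadratic character and $h_K$ its class number. Embed $K$ in $D$ so that $K\cap\cO=\cO_K$. Writing $D=K\oplus K\mathbf j$, we realize $D\otimes\RR$ as the matrices
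\[
\gamma=\begin{pmatrix}\alpha&\beta\\ \bar\beta&\bar\alpha\end{pmatrix},\qquad \nrd\gamma=|\alpha|^2-|\beta|^2,
\]
with $K$ diagonal. Those of positive norm act on the unit disk model of $\HH^2$, and
\begin{equation}\label{dist}
\sinh^2\big(\tfrac12\dist(0,\gamma0)\big)=|\beta|^2/\nrd\gamma .
\end{equation}
The letters $c,C$ denote positive constants that depend only on these data. Implied constants may also depend on the finitely many Bessel modes under consideration.

For $g\in G(\Ad)$ and a point $y=g_y0$ of the disk, with $g_y\in\mathrm{PSL}_2(\RR)$, put $\psi(g;y):=\psi(gg_y)$. This is $\psi$ read in the frame $g$. If $t=t_\psi>0$ and $y$ has geodesic polar coordinates $(r,\theta)$, then
\[
\psi(g;y)=\sum_{m\in\ZZ}\psi_m(g)\,\Phi_{m,t}(r)\,e^{im\theta}.
\]
Here $\psi_m$ is a unit vector of weight $2m$ in $\pi_\psi^U$. The function $\Phi_{m,t}$ is real, positive for small $r>0$, and equal, up to a constant of modulus one, to the $m$-th Fourier coefficient of $(\cosh r-\sinh r\cos\theta)^{-1/2-it}$. Consequently $\Phi_{m,t}(r/t)\to J_{|m|}(r)$ as $t\to\infty$, locally uniformly with all derivatives. Shifting the contour to $\Im\theta=\pm1$ gives
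\begin{equation}\label{Phi}
|\Phi_{m,t}(r)|\le e^{C(1+t)r-|m|}\qquad(0\le r\le\tfrac1{10}).
\end{equation}

Consider now the torus $E:=K^\times/\QQ^\times$ and the compact group $[E]:=E(\QQ)\backslash E(\Ad)$, with its probability Haar measure. A character $\rho$ of $[E]$ has \emph{type} $m$ if $\rho(z)=(z/\bar z)^m$ on $E(\RR)$. It has \emph{level} $n$ if it is trivial on $(\widehat\ZZ+n\widehat\cO_K)^\times$. There are $O(n^2)$ characters of level $n$ and any given type. We fix a character $\chi$ of level $1$ and type $1$.

Viewing $\rho$ as a Hecke character, we set $a_\rho(l):=\sum_{N\mathfrak b=l}\rho(\mathfrak b)\in\RR$ for $l$ prime to the level, and $a_m:=a_{\chi^m}$. We shall use the Siegel--Walfisz theorem for $K$ (see~\cite{Mit} and \cite[Section 5.10]{IK}): if $\rho\ne1$ has level $n$ and type $m$, with $n,|m|\le(\log x)^A$, then
\begin{equation}\label{SiW}
\sum_{p\le x,\ p\nmid n}a_\rho(p)\ll_A x\,e^{-c\sqrt{\log x}} .
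\end{equation}

For $g\in G(\Ad_f)$ we define the periods
\[
\psi_{\rho,g}(y):=\int_{[E]}\psi(zg;y)\,\overline{\rho(z)}\,dz,\qquad c_m(\psi):=\int_{[E]}\psi_m(z)\,\overline{\chi(z)}{}^m\,dz,
\]
so that $\psi_{\chi^m,1}(y)=c_m(\psi)\Phi_{m,t}(r)e^{im\theta}$. For $m\ge1$, the numbers $a_m(l)$ are the normalized coefficients of a holomorphic newform $\theta_m$ of weight $2m+1$, level $d_K$ and character $\eta$. Let $L_m(\psi):=L(\frac12,\pi_\psi\times\theta_m)$. Waldspurger's formula~\cite{Wa} states that
\[
|c_m(\psi)|^2=C\,\frac{L^\Sigma(\frac12,\pi_\psi\times\theta_m)}{L^\Sigma(1,\mathrm{Ad}\,\pi_\psi)}\prod_{v\in\Sigma}\int_{E(\QQ_v)}\langle\pi_v(z)\psi_{m,v},\psi_{m,v}\rangle\,\overline{\chi_v(z)}{}^m\,dz .
\]
Here $\Sigma$ consists of $\infty$ and the primes dividing $Nd_K$, the superscript omits these places, and the local vectors have norm one. For $v\in\Sigma$ the group $E(\QQ_v)$ is compact, so the local integral lies in $[0,C]$. The omitted Euler factors at finite places lie in $[c,C]$. Hence
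\begin{equation}\label{Wald}
|c_m(\psi)|^4\le C\,\omega_\psi\,|c_m(\psi)|^2L_m(\psi),
\end{equation}
and it will be important that $C$ does not depend on $m$.

Finally, let $p$ be split in $K$. Then $G(\QQ_p)/U_p$ is a $(p+1)$-regular tree with a base vertex $o$, and $E(\QQ_p)$ acts by translations along a line through $o$. Choose $g_p\in G(\QQ_p)$ so that $g_po$ is a neighbor of $o$ off this line. For a product $n$ of distinct split primes, put $g_n:=\prod_{p\mid n}g_p$. Only characters of level $n$ occur in the Fourier series of $z\mapsto\psi(zg_n;y)$.

\begin{lemma}\label{Lmove}
Let $\varphi$ be a smooth $U$-fixed vector in an irreducible automorphic representation with Hecke eigenvalues $b(p)$, and let $\rho$ have level $1$. Then
\begin{equation}\label{move}
\int_{[E]}\varphi(zg_n)\overline{\rho(z)}\,dz=\prod_{p\mid n}\frac{\sqrt p\,b(p)-a_\rho(p)}{p-1}\int_{[E]}\varphi(z)\overline{\rho(z)}\,dz .
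\end{equation}
Moreover, as the smallest prime factor of $n$ tends to infinity, the image of the Haar measure under $z\mapsto(zg_n,\chi(z))$ converges to the uniform measure on $SM_0\times\mathbb S^1$.
\end{lemma}

\begin{proof}
The function $g\mapsto\int\varphi(zg)\overline{\rho(z)}\,dz$ on the tree at $p$ is an eigenfunction of the adjacency operator, with eigenvalue $\sqrt p\,b(p)$. It transforms by $\rho$ under $E(\QQ_p)$. The two neighbors of $o$ on the line contribute $a_\rho(p)$ times its value at $o$. The other $p-1$ neighbors are permuted transitively by the units of $\cO_K\otimes\ZZ_p$, so the function is constant on them. Iterating over $p\mid n$ gives \eqref{move}.

For the second claim it suffices to test against products of such a $\varphi$ with a power of $\chi$. If the representation is nontrivial, it is infinite-dimensional, and each factor in \eqref{move} is $O(p^{-1/4})$. If $\varphi$ is constant, we use that $\chi$ has infinite order.
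\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S3}

Let $\cW$ be the space of real solutions of \eqref{Helm} on $\RR^2$, with the $C^\infty_{\rm loc}$ topology. Let $\cW_0$ be the set of $v\in\cW$ with the following property: for every nonempty open set $\mathcal U\subset SM_0$ there are Hecke eigenfunctions $\psi^{(j)}$, arbitrarily normalized and with eigenvalues tending to infinity, and frames $e_j\in\mathcal U$, such that $(\psi^{(j)})^{e_j}\to v$.

The set $\cW_0$ is closed and invariant under rotations. It is also invariant under translations. Indeed, if we parallel transport $e_j$ along the geodesic with initial velocity $\lambda_j^{-1/2}e_ja$, the rescaled changes of coordinates converge to $x\mapsto x+a$. We do not know yet that $\cW_0$ is a linear space. All the arithmetic input is contained in the next result, which is proved in Section~\ref{S5}.

\begin{proposition}\label{Pmodes}
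There is a constant $c_*>0$ with the following property. For every finite set $S$ of positive integers there are a subset $S'\subset S$ with $|S'|\ge c_*|S|$ and real numbers $\alpha_m$ such that $\cW_0$ contains all the functions
\[
\sum_{m\in S'}u_mJ_m(r)\cos(m\theta+\alpha_m),\qquad u_m\in\RR .
\]
\end{proposition}

We control neither the subset nor the phases, but this turns out to be harmless.

\begin{lemma}
$\cW_0=\cW$.
\end{lemma}

\begin{proof}
Divide $[\frac\pi6,\frac\pi3]$ into $n$ equal intervals and choose $\vartheta_k$ in the $k$-th one. We can require the numbers $\cos\vartheta_k$ to be linearly independent over $\QQ$, and likewise the numbers $\sin\vartheta_k$. Apply Proposition~\ref{Pmodes} to the integers $m_k:=\lfloor R\sin\vartheta_k\rfloor$ and let $R\to\infty$. Along a subsequence, $S'$ corresponds to a fixed set of indices $I_n$ with $|I_n|\ge c_*n$.

In Cartesian coordinates centered at $(R,0)$, we have $r-R\to x_1$ and $m_k\theta\to x_2\sin\vartheta_k$ in $C^\infty_{\rm loc}$. Normalize $J_{m_k}(R+\cdot)$ so that its Cauchy data at $0$ have norm one. By Bessel's equation, a subsequence converges to a nonzero solution of $f''+f\cos^2\vartheta_k=0$. Hence there are phases $\beta_k,\gamma_k$ such that $\cW_0$ contains
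\begin{equation}\label{prod}
\sum_{k\in I_n}u_k\cos(x_1\cos\vartheta_k+\beta_k)\cos(x_2\sin\vartheta_k+\gamma_k)
\end{equation}
for all real $u_k$. By translation invariance and Kronecker's theorem, $\cW_0$ then contains \eqref{prod} for all choices of the phases.

Now let $n\to\infty$, and take a weak limit point of the measures $\frac1n\sum_{k\in I_n}\delta_{\vartheta_k}$. It has mass at least $c_*$ and no atoms, so its support $\Theta$ is infinite. Each point of $\Theta$ is a limit of two distinct directions $\vartheta_k$ with $k\in I_n$. A plane wave $\cos(x_1\cos\vartheta+x_2\sin\vartheta+\beta)$ is a sum of two products like those in \eqref{prod}. Applying this to finitely many points of $\Theta$ at once, we see that $\cW_0$ contains the linear span of all plane waves with $\vartheta\in\Theta$.

This span is dense in $\cW$. Indeed, if a compactly supported distribution annihilates it, its Fourier transform vanishes at infinitely many points of the unit circle, and by analyticity on the whole circle. The distribution then annihilates every $J_m(r)e^{im\theta}$, and hence every element of $\cW$. The Hahn--Banach theorem completes the proof.
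\end{proof}

To conclude, take a dense sequence $(v_i)$ in $\cW$. Consider the frames $e\in SM_0$ for which some Hecke eigenfunction with $\lambda>j$ satisfies $\|\psi^e-v_i\|_{C^j(\{|x|\le j\})}<1/j$. This set is open, and it is dense by the lemma. The intersection over all $i,j$ is a dense $G_\delta$ set, and it consists exactly of the frames in which every $v\in\cW$ is a high energy limit. Since $\cW$ is invariant under $O(2)$, this condition depends only on the base point of the frame. We obtain a dense $G_\delta$ subset of $M_0$, and its preimage in $M$ is the set required in Theorem~\ref{T1}.

\section{Moments of toric periods}\label{S4}

Let $T\to\infty$, and let $\delta>0$ be a small absolute constant, to be fixed below. We set
\[
\ell:=\log T,\qquad H:=T/\ell,\qquad h(t):=e^{-(t-T)^2/H^2}+e^{-(t+T)^2/H^2},
\]
and note that $h\ge0$ on the spectrum. Let $d\mu:=\frac1{2\pi}t\tanh(\pi t)\,dt$ on $(0,\infty)$, and let $\Lambda:=\int h\,d\mu\asymp TH$. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for all $A$. Our family is
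\[
\cF:=\{\psi:|t_\psi-T|\le T\ell^{-1/3}\}.
\]
The eigenfunctions outside $\cF$ make a negligible contribution to any sum weighted by $h(t_\psi)$ whose terms are polynomially bounded in $T$ and $t_\psi$. We often omit the argument $\psi$ in such sums.

Let $X_p$, for $p\nmid N$, be independent random variables with the semicircle law on $[-2,2]$. Define $X(l)$ multiplicatively by $X(p^k):=U_k(X_p/2)$, with $U_k$ the Chebyshev polynomials of the second kind. A \emph{Hecke polynomial} of length $l_0$ is a real sum $Q=\sum_{l\le l_0}q_lX(l)$, and $Q(\psi):=\sum q_lb_\psi(l)$ is its value at $X_p=b_\psi(p)$. The $X(l)$ are orthonormal, and the Kuznetsov formula gives (see the Appendix)
\begin{equation}\label{Kuz}
\sum_{\psi\in\cF}h\,\omega\,Q^2\le C\Lambda\,\EE\,Q^2\qquad\text{if }l_0\le T^{1/4}.
\end{equation}

If $p$ divides neither $N$ nor the level of $\rho$, and $\Re s\ge0$, we put
\[
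\cE_{\rho,p}(x,s):=\sum_{k\ge0}\frac{a_\rho(p^k)U_k(x/2)}{p^{k(1/2+s)}},\qquad x\in[-2,2].
\]
This is $1-\eta(p)p^{-1-2s}$ times a tempered Rankin--Selberg Euler factor. In particular it is positive at $s=0$, and
\begin{equation}\label{Euler}
\log\cE_{\rho,p}=\frac{a_\rho(p)\,x}{p^{1/2+s}}+O\Big(\frac1p\Big),\qquad \partial_x\log\cE_{\rho,p}\ll\frac1{\sqrt p},\qquad \partial_s\log\cE_{\rho,p}\ll\frac{\log p}{\sqrt p}.
\end{equation}
We denote by $\EE_\rho$ the expectation when the $X_p$ are independent with densities $\cE_{\rho,p}(\cdot,0)$ relative to the semicircle law. Thus $\EE_\rho X(l)=a_\rho(l)/\sqrt l$.

\subsection{A trace formula}

An even function $q$, holomorphic on $|\Im t|\le1$, is \emph{admissible} if
\[
q^{(j)}(t)\ll_{j,A}H^{-j}\big(1+\big||\Re t|-T\big|/H\big)^{-A}
\]
on that strip. We let $k_q(r):=\int q(t)\Phi_{0,t}(r)\,d\mu$ and $\kappa_m(q,r):=\int q(t)\Phi_{m,t}(r)^2\,d\mu$.

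\begin{lemma}\label{Ltrace}
Let $q$ be admissible, let $\rho$ have type $m$, and let $r=\dist(0,y)\le T^{-3/4}$. For $g=g_n$ (including $g_1=1$),
\begin{equation}\label{trace}
\sum_\psi q(t_\psi)b_\psi(l)|\psi_{\rho,g}(y)|^2=\frac{\kappa_m(q,r)}{h_K}\int_{E(\Ad_f)}f_l(g^{-1}zg)\rho(z)\,dz+\Off(l,q).
\end{equation}
Here the image of $\widehat\cO_K^\times$ has volume one, and $\Off(l,q)$ is the integral against $\overline{\rho(z)}\rho(z')$, over $[E]^2$, of a smooth kernel independent of $\rho$. This kernel is negligible if $n\sqrt l\le T^{1/2}$. If $g=1$ and $\rho$ has level $1$, the integral in \eqref{trace} equals $\EE_\rho X(l)$.
\end{lemma}

\begin{proof}
The pretrace formula reads
\[
\sum_\psi q(t_\psi)b_\psi(l)\psi(zg;y)\psi(z'g;y)=\sum_{\gamma}f_l(g^{-1}z_f^{-1}\gamma z'_fg)\,k_q\big(\dist(z_\infty y,\gamma z'_\infty y)\big),
\]
where $\gamma$ runs over the elements of $G(\QQ)$ of positive norm. Integrate against $\overline{\rho(z)}\rho(z')$. The terms $\gamma\in E(\QQ)$ unfold to an integral over $E(\Ad)$. By the addition formula for $\Phi_{0,t}$, its archimedean factor is $\kappa_m(q,r)$. For $g=1$, its finite part is $l^{-1/2}$ times the sum of $\rho$ over the ideals of norm $l$. The remaining terms, those with $\beta\ne0$, define the kernel.

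Let $z_1,\dots,z_{h_K}\in\widehat K^\times$ represent the ideal classes. We may take $z_f\in z_i\widehat\cO_K^\times$ and $z'_f\in z_j\widehat\cO_K^\times$. Let $\mathfrak L_{ij}$ be the lattice $D\cap z_i\widehat\cO z_j^{-1}$, and let $n_{ij}$ be the quotient of the norms of the corresponding ideals. Each $\gamma$ that contributes has a representative in $n^{-1}\mathfrak L_{ij}$ of norm $n_{ij}l$. If $\beta\neq0$, then $|\beta|\gg1/n$, and \eqref{dist} gives $\dist(0,\gamma0)\gg1/(n\sqrt l)$. The contributing $\gamma$ form at most $l^2$ cosets of a conjugate of $\Gamma$, so $O(l^2e^R)$ of them have $\dist(0,\gamma0)\le R$. The kernel is therefore negligible when $n\sqrt l\le T^{1/2}$, by \eqref{kdecay}.
\end{proof}

\subsection{Weights and mollifiers}

Set $P:=\ell^{1/10}$ and $\ell_0:=\lfloor\ell^{4/5}\rfloor$. Suppose that we are given numbers $x_p\in[-1,1]$ for $p\le P$, $p\nmid N$. All estimates in this section are uniform in them. Define
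\[
w:=\prod_{p\le P,\ p\nmid N}w_p(X_p),\qquad w_p(x):=C_p\Big(1-\frac{(x-x_p)^2}{16}\Big)^{2\ell_0},\qquad \EE\,w_p=1 .
\]
Then $w$ is the square of a Hecke polynomial. Its length and the sum of the moduli of its coefficients are $\exp O(P\ell_0)=T^{o(1)}$. By Laplace's method,
\begin{equation}\label{wp}
\max_{[-2,2]}w_p\ll\ell_0^{1/2},\qquad \EE\big[w_p\,(X_p-x_p)^2\big]\ll\ell_0^{-1}.
\end{equation}
Together with \eqref{Euler}, this yields
\begin{equation}\label{pin}
\EE_\rho w_p=\cE_{\rho,p}(x_p,0)\big(1+O((p\ell_0)^{-1/2})\big),
\end{equation}
and the product of these errors over $p\le P$ is $1+o(1)$.

Fix a real $F\in C_c^\infty((-1,1))$ with $F'(0)=-1$. For $m\ge1$ we define
\[
\fM_m:=\sum_{l:\ p\mid l\Rightarrow p>P}\frac{\text{\rm m\"ob}(l)\,a_m(l)}{\sqrt l}\,F\Big(\frac{\log l}{\delta\ell}\Big)X(l),
\]
where m\"ob is the M\"obius function, and we set
\[
A_m:=\EE_{\chi^m}w,\qquad \fv:=\prod_{p\le P}\Big(1-\frac1p\Big),\qquad \fa_m:=\frac{A_m}{\fv\,\ell}.
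\]

\begin{proposition}\label{Pmom}
There are constants $c,C$, independent of $m$, such that for each $m\ge1$ and all $T$ large enough in terms of $m$,
\begin{align}
\sum_{\cF}h\,w\,|c_m|^2&\le C\Lambda A_m,\label{M0}\\
\sum_{\cF}h\,w\,|c_m|^2|\fM_m|&\ge c\,\Lambda\fa_m,\label{M1}\\
\sum_{\cF}h\,w\,|c_m|^2L_m\fM_m^2&\le C\Lambda\fa_m^2 .\label{M2}
\end{align}
\end{proposition}

\begin{proof}
Write $\rho=\chi^m$, $a=a_m$ and $\cE_p=\cE_{\rho,p}$. We apply Lemma~\ref{Ltrace} with $g=1$ and $r=1/T$. For $\psi\in\cF$,
\[
|\psi_{\rho,1}(y)|^2=(1+o(1))J_m(1)^2|c_m|^2,\qquad \kappa_m(h,r)=(1+o(1))J_m(1)^2\Lambda .
\]
Since $J_m(1)\ne0$, this factor cancels from all the estimates. As $A_m\ge e^{-C\sqrt P}$, negligible errors can be ignored, and \eqref{M0} follows at once.

\smallskip\noindent\emph{Step 1: the first moment.}
Write $F(x)=\int\widehat F(\xi)e^{-(1+i\xi)x}d\xi$ with $\widehat F$ rapidly decreasing, and put $u:=(1+i\xi)/(\delta\ell)$. Then
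\[
\EE_\rho\fM_m=\int\widehat F(\xi)\prod_{p>P}\big(1-a(p)^2p^{-1-u}\big)\,d\xi .
\]
For $p>P$ we have $a(p)^2=1+\eta(p)+a_{2m}(p)$. By \eqref{SiW} and the prime number theorem for $\eta$, the sum $\sum_{p>P}(\eta(p)+a_{2m}(p))p^{-1-s}$ is $o(1)$ for $\Re s>0$, $|s|\le1$. Comparing with $\zeta(1+s)$, we get
\begin{equation}\label{zeta}
\exp\sum_{p>P}\frac{a(p)^2}{p^{1+s}}=(1+o(1))\frac{\fv}{s}\qquad(\Re s>0,\ |s|\ll\ell^{-1/2}).
\end{equation}
The product in the integrand is always $\ell^{O(1)}$, so we may restrict to $|\xi|\le\ell^{1/2}$. Since $\int(1+i\xi)\widehat F\,d\xi=1$, we obtain $\EE_\rho\fM_m=(1+o(1))/(\fv\delta\ell)$. Now $w$ and $\fM_m$ are independent, so Lemma~\ref{Ltrace} gives \eqref{M1}.

\smallskip\noindent\emph{Step 2: the approximate functional equation.}
We have
\[
L(\tfrac12+s,\pi_\psi\times\theta_m)=Z(s)\sum_{(\nu,N)=1}\frac{b_\psi(\nu)a(\nu)}{\nu^{1/2+s}},\qquad Z(s):=L^{(N)}(1+2s,\eta)\prod_{p\mid N}\frac1{1-p^{-2-2s}} .
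\]
This $L$-function is entire and self-dual. Its conductor is $(Nd_K)^2$, and the ratio of its archimedean and conductor factors at $\frac12+s$ and at $\frac12$ is
\[
\mathcal G_t(s):=\Big(\frac{Nd_K}{4\pi^2}\Big)^s\prod_\pm\frac{\Gamma(\frac12+m+s\pm it)}{\Gamma(\frac12+m\pm it)},\qquad t=t_\psi .
\]
Take an even bump function $\phi$ of Gevrey class $2$, supported in $[-\delta,\delta]$ and with integral one. Then $\Omega(s):=\int\phi(x)T^{sx}dx$ is even and entire, with $\Omega(0)=1$ and
\begin{equation}\label{Om}
|\Omega(s)|\le CT^{\delta|\Re s|}\exp(-c|s\ell|^{1/2}).
\end{equation}
If $c_m(\psi)\ne0$, then $L_m(\psi)\neq0$ by \eqref{Wald}, so the root number is $+1$. The usual contour shift \cite[Theorem 5.3]{IK} then shows that, for all $\psi\in\cF$,
\[
|c_m|^2L_m=|c_m|^2\!\!\sum_{(\nu,N)=1}\!\frac{b_\psi(\nu)a(\nu)}{\sqrt\nu}V_{t_\psi}(\nu),\qquad V_t(\nu):=\frac1{\pi i}\int_{\Re s=1/\ell}\!\!Z(s)\mathcal G_t(s)\Omega(s)\nu^{-s}\frac{ds}s .
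\]
Moving the contour to the right, we see that the terms with $\nu>T^{2+2\delta}$ are negligible. By Stirling's formula, and because $m\ge1$, the functions $t\mapsto h(t)(\nu\partial_\nu)^jV_t(\nu)$ are admissible, uniformly in $\nu$. We can therefore apply Lemma~\ref{Ltrace} term by term, with $q_\nu(t):=h(t)V_t(\nu)$.

\smallskip\noindent\emph{Step 3: the diagonal terms.}
After restoring the negligible tail in $\nu$, these terms add up to
\[
\frac1{h_K}\int h(t)\Phi_{m,t}(r)^2\bigg(\frac1{\pi i}\int_{\Re s=1/\ell}Z(s)\mathcal G_t(s)\Omega(s)\mathcal D(s)\frac{ds}s\bigg)d\mu(t),
\]
where $\mathcal D(s):=\sum_{(\nu,N)=1}a(\nu)\nu^{-1/2-s}\,\EE_\rho[X(\nu)w\fM_m^2]$. It suffices to bound the bracket by $C\fa_m^2$ for $|t-T|\le T\ell^{-1/3}$. With $u'$ defined from $\xi'$ as $u$ was from $\xi$, independence gives
\[
\mathcal D(s)=\iint\widehat F(\xi)\widehat F(\xi')\prod_{p\le P,\ p\nmid N}\EE_\rho\big[w_p\,\cE_p(X_p,s)\big]\prod_{p>P}\mathcal D_p\;d\xi\,d\xi',
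\]
where
\begin{align*}
\mathcal D_p&=\EE\Big[\cE_p(X_p,0)\,\cE_p(X_p,s)\Big(1-\frac{a(p)X_p}{p^{1/2+u}}\Big)\Big(1-\frac{a(p)X_p}{p^{1/2+u'}}\Big)\Big]\\
&=1+\frac{a(p)^2}p\big(p^{-s}+p^{-u-u'}-p^{-u}-p^{-u'}-p^{-s-u}-p^{-s-u'}\big)+O(p^{-3/2}).
\end{align*}
The first product is always at most $e^{C\sqrt P}$, with $\sqrt P=\ell^{1/20}$, and the second is always $\ell^{O(1)}$. By \eqref{Om} we may thus assume that $|s|\le\ell^{-1/2}$. In this range $|Z(s)\mathcal G_t(s)|\le C$, and the first product is $(1+o(1))A_m^2$ by \eqref{Euler} and \eqref{wp}. We may then also assume that $|\xi|,|\xi'|\le\ell^{1/2}$. By \eqref{zeta}, the second product has modulus
\[
(1+o(1))\bigg|\frac{uu'(s+u)(s+u')}{\fv^2\,s\,(u+u')}\bigg|\le\frac{C}{(\fv\ell)^2}(1+|\xi|)^2(1+|\xi'|)^2(1+|s\ell|)^2 .
\]
Integrating and using \eqref{Om}, we obtain the bound $C\fa_m^2$, with $C$ independent of $m$.

\smallskip\noindent\emph{Step 4: the off-diagonal terms.}
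We need Harcos' bound for shifted convolutions~\cite[Theorem 1]{Ha}, in the following special case. Let $B_1,B_2$ be the normalized coefficients of two fixed holomorphic cusp forms of any level and character. Let $W$ be supported in $[Y,2Y]$, with $W^{(j)}\ll_j(Y_1/Y)^j$ and $Y,Y_1\ge1$. Then, for all positive integers $n_1,n_2$,
\begin{equation}\label{Har}
\sum_\nu B_1(n_1\nu+n_2)B_2(\nu)W(\nu)\ll_\varepsilon Y_1^{11/10}(n_1Y+n_2)^{9/10+\varepsilon}.
\end{equation}
By linearity this holds for all cusp forms on $\Gamma_1(N')$, for any fixed $N'$.

The Hecke polynomial $w\fM_m^2$ has length and coefficient sum at most $T^{3\delta}$. Use the Hecke relations
\[
b_\psi(\nu)b_\psi(l)=\sum_{d\mid(\nu,l)}b_\psi\Big(\frac{\nu l}{d^2}\Big),\qquad a(d\nu)=\sum_{d'\mid(d,\nu)}\text{m\"ob}(d')\eta(d')\,a\Big(\frac d{d'}\Big)a\Big(\frac\nu{d'}\Big),
\]
and a smooth dyadic partition of unity. The off-diagonal contribution becomes a combination, with coefficient sum $T^{O(\delta)}$, of sums
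\begin{equation}\label{block}
\sum_{(\nu,N)=1}\frac{a(\nu)}{\sqrt\nu}\,\varpi(\nu/Y)\Off(l_1\nu,q_{l_2\nu}).
\end{equation}
Here $l_1,l_2\le T^{O(\delta)}$, $Y\le T^{2+2\delta}$, and $\varpi$ is a fixed smooth function supported in $[1,2]$.

Write $\gamma$ as a rotation, times a translation along the real axis, times a rotation. The two rotations multiply to the rotation defined by $\alpha$. In the notation of the proof of Lemma~\ref{Ltrace}, this gives
\[
\Off(l,q)=\frac1{2h_K^2\sqrt l}\sum_{i,j}\overline{\rho(z_i)}\rho(z_j)\sum_{\substack{\gamma\in\mathfrak L_{ij},\ \beta\ne0\\ \nrd\gamma=n_{ij}l}}\Big(\frac{\bar\alpha}\alpha\Big)^m\,\widetilde k_q\Big(\frac{|\beta|^2}{n_{ij}l}\Big).
\]
The number $\widetilde k_q(\sinh^2\frac R2)$ is the average of $k_q(\dist(zy,\tau_Rz'y))\overline{\rho(z)}\rho(z')$ over $z,z'\in E(\RR)$, where $\tau_R$ is the translation by $R$.

By \eqref{kdecay}, we may discard in \eqref{block} every $\beta$ with $|\beta|^2>T^{2\delta-2}l_1Y$. This leaves $T^{O(\delta)}$ values of $\beta$, and none unless $Y\ge T^{2-O(\delta)}$. For each of them, $\alpha$ ranges over a coset of the lattice $\mathfrak L_{ij}\cap K$, subject to
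\[
|\alpha|^2=n_{ij}l_1\nu+|\beta|^2 .
\]
Only finitely many cosets occur. For a suitable fixed integer $N_0$, the sum of $\bar\alpha^{2m}\exp(2\pi iN_0|\alpha|^2\tau)$ over each coset is a cusp form in $\tau$, of weight $2m+1$, on some $\Gamma_1(N')$~\cite[Section 2]{Sh}. Up to a constant, its normalized coefficients are the sums of $(\bar\alpha/\alpha)^m$ with $|\alpha|^2$ fixed. The numbers $a(\nu)1_{(\nu,N)=1}$ are also the normalized coefficients of a fixed cusp form. Hence, for each $\beta$, the sum over $\nu$ has the form \eqref{Har}, with $n_1=N_0n_{ij}l_1$, $n_2=N_0|\beta|^2$ and the weight
\[
W(\nu)=\nu^{-1}\varpi(\nu/Y)\,\widetilde k_{q_{l_2\nu}}\big(|\beta|^2/(n_{ij}l_1\nu)\big).
\]
Here $R\ll T^{\delta-1}$. For $x=\sinh^2\frac R2$ we have $x\partial_x=\tanh(\frac R2)\partial_R$, so \eqref{kder} gives $W^{(j)}\ll_jT^2Y^{-1}(T^{\delta}/Y)^j$. By \eqref{Har}, the whole off-diagonal contribution is $O(T^{9/5+O(\delta)})$, and the constant in the exponent is absolute. We now fix $\delta<\frac1{12}$ so small that this is $O(T^{19/10})$. Since $\Lambda\fa_m^2=T^{2+o(1)}$, the bound \eqref{M2} follows.
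\end{proof}

\section{Proof of Proposition~\ref{Pmodes}}\label{S5}

Fix the set $S$, and let $\mathcal S:=\{\chi^{\pm m}:m\in S\}$. Note that $\log P=\frac1{10}\log\ell$, so that
\[
\cA:=2^{(\log P)^2}
\]
grows faster than any power of $\ell$.

\subsection{Choice of the weight}

We use two disjoint sets of primes, and take $x_p:=0$ at all other primes. The first set amplifies the modes in $S$:
\[
x_p:=\frac{(\log P)^2}{\sqrt p}\sum_{m\in S}a_m(p)\qquad(\sqrt P<p\le P).
\]

The second set will be used to adjust them. Fix $\theta_*$ with $\theta_*/\pi$ irrational, so that the numbers $y_m:=2\cos m\theta_*$ are distinct. Consider the grid
\[
\mathcal V:=\big\{\pm\ell^{-1/5}(1+1/\log P)^j:j\ge0\big\}\cap[-\ell^{-1/10},\ell^{-1/10}],
\]
which has $O((\log P)^2)$ points. By \eqref{SiW}, the numbers $\chi(\mathfrak p)$ are equidistributed on the circle. Hence, for each $m\in S$, $\sigma\in\mathcal V$ and $1\le i\le200$, we can choose a different split prime $p=p(m,\sigma,i)$ in $[(\log P)^5,2(\log P)^5]$, in such a way that $a_{m'}(p)=y_{m'}+o(1)$ for all $m'\in S$, uniformly. We call these the \emph{tuning primes}, and we set
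\[
x_p:=\frac{a_m(p)+\sigma}{\sqrt p}\qquad(p=p(m,\sigma,i)).
\]
All the $x_p$ lie in $[-1,1]$ when $T$ is large. Let $\mathcal N$ be the set of products of $200|S|$ distinct tuning primes. Its cardinality and its elements are at most $(\log P)^{O(1)}$.

Let $\rho$ have level $n\in\mathcal N\cup\{1\}$ and type $m$. We have $a_\rho(p)a_{m'}(p)=a_{\rho\chi^{m'}}(p)+a_{\rho\chi^{-m'}}(p)$ for $p>\sqrt P$. Therefore \eqref{Euler} and \eqref{pin} give
\[
\log\prod_{p\le P,\ p\nmid Nn}\EE_\rho w_p=(\log P)^2\sum_{\rho'\in\mathcal S}\ \sum_{\sqrt P<p\le P}\frac{a_{\rho\rho'}(p)}p+O(\log\log P).
\]
The inner sum is always $O(1)$. If $|m|\le(\log P)^3$, then by \eqref{SiW} it equals $\log2$ or $0$, according to whether $\rho\rho'$ is trivial or not, up to an error $O(e^{-c\sqrt{\log P}})$. Hence
\begin{equation}\label{Am}
A_m=\cA\,(\log P)^{O(1)}\qquad(m\in S),
\end{equation}
while for $\rho\notin\mathcal S$,
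\begin{equation}\label{others}
\prod_{p\le P,\ p\nmid Nn}\EE_\rho w_p\le\begin{cases}(\log P)^{O(1)}&\text{if }|m|\le(\log P)^3,\\ e^{O((\log P)^2)}&\text{in general.}\end{cases}
\end{equation}

\subsection{The remaining characters}

For $n\in\mathcal N$, split the Fourier series on $[E]$ as
\begin{equation}\label{split}
\psi(zg_n;y)=\sum_{\rho\in\mathcal S}\psi_{\rho,g_n}(y)\rho(z)+\cR_n(z,y),
\end{equation}
and set
\[
\cR(\psi):=\sum_{n\in\mathcal N}T^2\int_{\dist(0,y)\le(\log P)/T}\int_{[E]}|\cR_n(z,y)|^2\,dz\,dy .
\]

\begin{lemma}\label{Lrem}
$\sum_\cF h\,w\,\cR\le\Lambda\,\ell^{O(1)}$.
\end{lemma}

\begin{proof}
Fix $n$ and $y$. By Parseval's identity and positivity, it is enough to bound the sum over $\rho\notin\mathcal S$ of $\sum_\psi h\,w\,|\psi_{\rho,g_n}(y)|^2$, which we compute with Lemma~\ref{Ltrace}. The sum of the off-diagonal terms over all $\rho$ is the integral of a negligible kernel over the diagonal of $[E]^2$. It remains negligible after the finitely many $\rho\in\mathcal S$ are removed.

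The diagonal term vanishes unless $\rho$ has level $n$, and then its finite part is a product over the primes $p\le P$ not dividing $N$. If $p\nmid n$, the factor is $\EE_\rho w_p$. If $p\mid n$, it is the integral over $z\in E(\QQ_p)$ of $\rho(z)$ times the matrix entry, between $g_po$ and $zg_po$, of $w_p$ applied to the Hecke operator on the tree. This operator has spectrum $[-2,2]$, so the entry is $O(\ell_0^{1/2})$ by \eqref{wp}. It vanishes unless the two vertices are within distance $4\ell_0$, which confines $z$ to a set of measure $O(\ell_0)$. As $n$ has boundedly many prime factors, these primes contribute $\ell^{O(1)}$.

Finally, $\kappa_m(h,r)\le\Lambda\ell^{O(1)}e^{-2|m|}$ for $r\le(\log P)/T$, by \eqref{Phi}, and there are $O(n^2)$ characters of each type. The lemma follows from \eqref{others} on summing over $m$ and $n$ and integrating in $y$.
\end{proof}

\subsection{Choice of the eigenfunction}

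Give each $\psi\in\cF$ the mass $\mathfrak m(\psi):=h\,w\,\omega$. By \eqref{Kuz}, the total mass is at most $C\Lambda$. For $m\in S$ and a small constant $c_1$, let
\[
\cF_m:=\{\psi\in\cF:|c_m(\psi)|^2|\fM_m(\psi)|\ge c_1\fa_m\omega_\psi\}.
\]
If $c_1$ is small enough, independently of $m$, the complement of $\cF_m$ contributes at most half of the lower bound \eqref{M1}. By the Cauchy--Schwarz inequality, \eqref{Wald} and \eqref{M2},
\[
(c\Lambda\fa_m)^2\le\mathfrak m(\cF_m)\sum_\cF h\,w\,\frac{|c_m|^4}{\omega}\fM_m^2\le C\,\mathfrak m(\cF_m)\,\Lambda\fa_m^2 .
\]
Thus $\mathfrak m(\cF_m)\ge c\Lambda$. Summing over $m\in S$, we find $c_*>0$, independent of $S$, such that the eigenfunctions lying in at least $c_*|S|$ of the sets $\cF_m$ have mass at least $c\Lambda$.

By Markov's inequality, each of the following conditions fails only on a set of mass $o(\Lambda)$:
\begin{enumerate}
\item $|b_\psi(p)-x_p|\le\ell^{-1/3}$ for all tuning primes $p$. By \eqref{Kuz} and \eqref{wp}, the exceptional mass is $O(\Lambda(\log P)^2\ell^{2/3}/\ell_0)$.
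\item $|\fM_m(\psi)|\le\ell^3$ for all $m\in S$. This follows from \eqref{Kuz}, since $\EE[w\fM_m^2]\ll\prod_{p\le T}(1+4/p)\ll\ell^4$.
\item $|c_m(\psi)|^2\le\ell A_m\omega_\psi$ for all $m\in S$, by \eqref{M0}.
\item $\cR(\psi)\le\ell^{C_S}\omega_\psi$, for a large constant $C_S$, by Lemma~\ref{Lrem}.
\end{enumerate}
So, for every large $T$, there are $\psi\in\cF$ satisfying (1)--(4) and a set $S'\subset S$ with $|S'|\ge c_*|S|$ such that $\psi\in\cF_m$ for all $m\in S'$. By \eqref{Am}, the numbers $d_m:=|c_m(\psi)|/\sqrt{\omega_\psi\cA}$ satisfy
\begin{equation}\label{dm}
d_m\le\ell\quad(m\in S),\qquad d_m\ge\ell^{-3}\quad(m\in S').
\end{equation}
We pass to a sequence $T\to\infty$ along which $S'$ is constant and $\arg c_m(\psi)$ converges to some $\alpha_m$ for each $m\in S'$.

\subsection{Choice of the point}

Let real numbers $u_m$, $m\in S'$, be given. Since $\cW_0$ is closed, we may assume that they are nonzero. We will take
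\[
n:=\prod_{m\in S}\ \prod_{i=1}^{200}p(m,\sigma_{m,i},i)\in\mathcal N
\]
for suitable $\sigma_{m,i}\in\mathcal V$. By (1), for $p=p(m',\sigma,i)$ and $m\in S$,
\[
\sqrt p\,b_\psi(p)-a_m(p)=a_{m'}(p)-a_m(p)+\sigma+O(\ell^{-1/4}).
\]
This is $(1+o(1))\sigma$ if $m'=m$, and $y_{m'}-y_m+o(1)$ otherwise. Therefore
\[
\prod_{p\mid n}\big(\sqrt p\,b_\psi(p)-a_m(p)\big)=(1+o(1))\,K_m\prod_{i=1}^{200}\sigma_{m,i},\qquad K_m:=\prod_{m'\in S\setminus\{m\}}(y_{m'}-y_m)^{200}\neq0 .
\]
Products of $200$ elements of $\mathcal V$ approximate, within a factor $1+o(1)$, every real number with modulus in $[\ell^{-39},\ell^{-21}]$. In view of \eqref{dm}, we can arrange that
\[
\prod_i\sigma_{m,i}=(1+o(1))\frac{\ell^{-30}u_m}{K_md_m}\quad(m\in S'),\qquad \prod_i\sigma_{m,i}=(1+o(1))\,\ell^{-39}\quad(m\in S\setminus S').
\]
Put $\Xi:=2\ell^{-30}\sqrt{\omega_\psi\cA}\,/\prod_{p\mid n}(p-1)$ and $u_m:=0$ for $m\in S\setminus S'$. Then \eqref{move} and \eqref{split} give
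\begin{equation}\label{final}
\frac{\psi(zg_n;y)}\Xi=\Re\sum_{m\in S}\big(u_me^{i\alpha_m}+o(1)\big)\,\chi(z)^m\,\Phi_{m,t_\psi}(r)e^{im\theta}+\frac{\cR_n(z,y)}\Xi,
\end{equation}
where the $o(1)$ terms do not depend on $z$ or $y$.

Now fix a nonempty open set $\mathcal U\subset SM_0$ and $\varepsilon>0$. By Lemma~\ref{Lmove}, the set of $z\in[E]$ with $zg_n\in\mathcal U$ and $|\chi(z)-1|<\varepsilon$ has measure bounded below as $T\to\infty$. By (4), it contains a point $z$ such that
\[
T^2\int_{\dist(0,y)\le(\log P)/T}\Big|\frac{\cR_n(z,y)}\Xi\Big|^2dy\le\frac{\ell^{O(1)}}{\cA}\longrightarrow0 .
\]
The function $\cR_n(z,\cdot)$ is an eigenfunction of the hyperbolic Laplacian with eigenvalue $\lambda=(1+o(1))T^2$. By elliptic estimates, the last term of \eqref{final} tends to zero in $C^\infty_{\rm loc}(\RR^2)$ after rescaling by $\lambda^{-1/2}$.

Letting $\varepsilon\to0$ slowly, we conclude that in the frames $e:=zg_n\in\mathcal U$,
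\[
\Xi^{-1}\psi^e\longrightarrow\sum_{m\in S'}u_mJ_m(r)\cos(m\theta+\alpha_m)\qquad\text{in }C^\infty_{\rm loc}(\RR^2).
\]
The set $S'$ and the phases $\alpha_m$ were fixed before the $u_m$ and $\mathcal U$ were chosen. This proves Proposition~\ref{Pmodes}, and with it Theorem~\ref{T1}.\qed

\appendix
\section{Estimates for the Selberg and Kuznetsov transforms}

Let $q$ be admissible. Differentiating the integral representation of $\Phi_{0,t}$ under the integral sign, we find that
\begin{equation}\label{kder}
\big|\nabla^j_{y,y'}\,k_q(\dist(y,y'))\big|\ll_jT^{2+j}\qquad(\dist(y,y')\le1).
\end{equation}
Let $\widehat q$ be the Fourier transform of $q$. Shifting the contour to $\Im t=\pm1$ and integrating by parts gives $\widehat q\,'(x)\ll_AT^2(1+H|x|)^{-A}e^{-|x|}$. Up to a constant factor, $k_q(r)$ equals $\int_r^\infty\widehat q\,'(x)(\cosh x-\cosh r)^{-1/2}dx$ \cite[Section 1.8]{Iw}. Hence
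\begin{equation}\label{kdecay}
k_q(r)\ll_AT^{-A}e^{-5r/4}\qquad(r\ge T^{\delta/2-1}).
\end{equation}

To prove \eqref{Kuz}, apply the Kuznetsov formula for $\Gamma_0(N)$ \cite[Theorem 9.3]{Iw} with the test function $h$, and sum against $q_lq_{l'}$. All the spectral terms are nonnegative. An $L^2$-normalized newform of level $N$, with first coefficient $\varrho(1)$, has $|\varrho(1)|^2/\cosh\pi t\asymp_N1/L(1,\mathrm{Ad})$. So the spectral side is at least $c\sum_\cF h\,\omega\,Q^2$. The diagonal term is $C\Lambda\sum q_l^2=C\Lambda\,\EE Q^2$.

The Kloosterman sums of modulus $n$ are weighted by a constant multiple of
\[
\frac1n\int_\RR J_{2it}(x)\frac{h(t)\,t}{\cosh\pi t}\,dt,\qquad x=\frac{4\pi\sqrt{ll'}}n\ll T^{1/4}.
\]
Move the contour to $\Im t=-A$, with $A$ a large integer. On that line, Poisson's integral for the Bessel function gives $J_{2it}(x)/\cosh\pi t\ll_A(x/(1+|t|))^{2A}$. The residues at $t=-i(k+\frac12)$ are $O_A(xe^{-\ell^2/2})$. The integral is thus $x$ times a negligible quantity. By Weil's bound, the Kloosterman terms contribute a negligible multiple of $\sum q_l^2$, and \eqref{Kuz} follows.

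\end{document}
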